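\documentclass{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Div}{div}

\begin{document}

\title{Fluctuations of random surfaces with monotone potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Brascamp, Lieb and Lebowitz asked in 1975 whether a lattice surface with a general nearest neighbor potential fluctuates like the Gaussian free field. Upper bounds usually rely on a restoring force, which is absent for the uniformly chosen Lipschitz function (the hammock potential). We consider real-valued surfaces on $\Z^d$, $d\ge2$, that vanish outside a finite set without holes.

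We prove that for every even potential $U$ that is non-decreasing on $[0,\infty)$ and satisfies $0<\int e^{-U}<\infty$, the covariance is bounded above and below, as a quadratic form, by constant multiples of the Green function. In particular, the hammock surface is localized in every dimension $d\ge3$ and has logarithmic variance for $d=2$. We also show that reflected Brownian motion on the Lipschitz functions on a cube of side $N$ has a spectral gap of order $N^{-2}$. The proof carries the mean-square contraction method for energy exchange models over to the contacts between neighboring heights.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation and related works}

The harmonic crystal serves as a model of interfaces because its large scale fluctuations are believed not to depend on the details of the interaction. The variance of a height should grow logarithmically with the system size in two dimensions and stay bounded in higher dimensions. Brascamp, Lieb and Lebowitz \cite{BLL} posed the problem of proving this for general potentials $U$; see also the survey \cite{Vel}. Their test case is the hammock potential, which is zero on $[-1,1]$ and infinite elsewhere.

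For uniformly convex $U$ the upper bound follows from the Brascamp--Lieb inequality \cite{BL}. Later results include $U(t)=|t|$ \cite{BFL}, certain non-convex perturbations \cite{CDM} and Gaussian mixtures \cite{BS}. The works closest to ours are the following three. Magazinov and Peled \cite{MaP} treat, on the torus, convex potentials with $U''>0$ almost everywhere. Dario \cite{Dar} treats, also on the torus, twice differentiable convex potentials which may have flat pieces but whose second derivative grows polynomially. Sellke \cite{Sel} proves localization on transient graphs when $U'(t)\ge\min(\varepsilon t,(1+\varepsilon)/t)$ for $t>0$.

None of these covers the hammock potential. For that model Mi{\l}o\'s and Peled \cite{MiP} proved the logarithmic lower bound on the two-dimensional torus, and Cohen-Alloro and Peled \cite{CP} obtained the underlying gradient estimate without reflection positivity. Localization of the integer-valued analogue is known in high dimensions \cite{Pel}. We know of no proof of localization for the real-valued model on $\Z^3$.

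Here we settle the question for all even monotone potentials. No convexity, regularity or growth condition is imposed beyond the integrability of $e^{-U}$, and the estimate holds for all linear observables.

The idea comes from the work of Grigo, Khanin and Sz\'asz \cite{GKS} on energy exchange chains. They drive two copies of a chain with the same noise and show that the distance between the copies contracts in mean square, at a rate given by a discrete Laplacian. The distance is measured through partial sums, that is, in a discrete $H^{-1}$ norm. Reversibility then turns the contraction into an $L^2$ estimate. See \cite{CLL,CQS} for later work on such chains. We observe that an energy exchange is hidden in the hard constraints of a Lipschitz surface, and that it can replace the missing convexity.

\subsection{Description of the model}

Let $d\ge2$. Throughout, $\Lambda\subset\Z^d$ is a finite non-empty set whose complement is connected. We regard $\phi\in\R^\Lambda$ as a function on $\Z^d$ that vanishes off $\Lambda$. An edge $e=\{x,x+\mathbf e_i\}$ has base point $x_e=x$, and we set $\nabla_e\phi=\phi_{x+\mathbf e_i}-\phi_x$. Let $E_\Lambda$ be the set of edges with at least one endpoint in $\Lambda$.

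We assume that the potential $U\colon\R\to\R\cup\{+\infty\}$ satisfies
\begin{equation}\label{eq:U}
U\text{ is even},\qquad U\text{ is non-decreasing on }[0,\infty),\qquad 0<\int_\R e^{-U(t)}\,dt<\infty .
\end{equation}
The random surface has the law
\begin{equation}\label{eq:model}
\PP(d\phi)=\frac1Z\exp\Big(-\sum_{e\in E_\Lambda}U(\nabla_e\phi)\Big)\prod_{x\in\Lambda}d\phi_x .
\end{equation}
Here $Z$ is finite because $e^{-U}$ is bounded and the differences $\phi_{x+\mathbf e_1}-\phi_x$, $x\in\Lambda$, are linear coordinates on $\R^\Lambda$.

For $f\in\R^\Lambda$ let $\psi=G_\Lambda f\in\R^\Lambda$ be determined by
\[
\sum_{e\in E_\Lambda}\nabla_e\psi\,\nabla_ev=\ip fv\qquad\text{for all }v\in\R^\Lambda .
\]
Thus $G_\Lambda$ is the Dirichlet Green function, which is the covariance of the Gaussian free field, and $\ip f{G_\Lambda f}=\sum_e(\nabla_e\psi)^2$. Our main result is that
\begin{equation}\label{eq:main}
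c\,\ip f{G_\Lambda f}\le\Var\ip f\phi\le C\,\ip f{G_\Lambda f}\qquad\text{for all }f\in\R^\Lambda,
\end{equation}
where the constants $0<c\le C<\infty$ depend only on $d$ and $U$.

We write $B(x,r)$ for the box $\{y:|y-x|_\infty\le r\}$. The distance between two edges is the $\ell^\infty$ distance between their base points. A \emph{chain} is a sequence of distinct edges in which consecutive edges are at distance at most one. A self-avoiding path is a chain, and any two edges of a plaquette (a unit square) are at distance at most one. Derivatives in $\R^\Lambda$ are denoted by $\partial_x=\partial/\partial\phi_x$, and $\partial F=(\partial_xF)_{x\in\Lambda}$.

\subsection{Outline of the paper}

Section~\ref{sec:special} deals with the uniform measure on the polytope $\{|\nabla_e\phi|\le a_e\}$. The following picture guides the argument, although the proofs do not use it. Drive two nearby reflected Brownian motions in the polytope with the same noise. Their difference $v$ is constant until the constraint of an edge $\{x,y\}$ is reached. At that moment $v_x$ and $v_y$ are both replaced by $(v_x+v_y)/2$. This is the exchange map of \cite{GKS} with splitting ratio $1/2$. The difficulty is that the exchanges are triggered by the surface instead of by independent clocks.

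We work with the time-integrated form of this coupling, which is the Helffer--Sj\"ostrand representation \cite{HS,NS}. Proposition~\ref{prop:contraction} bounds the mean-square contraction rate from below by a discrete Laplacian with random weights, and Theorem~\ref{thm:weighted} converts this into an $L^2$ estimate. Compensating for degenerate conductances by random weights is an idea of Mourrat and Otto \cite{MO}, applied to surfaces in \cite{Dar}. Their weights come from averages over time. Ours come from the geometry of sections of the polytope.

In Section~\ref{sec:general} we write \eqref{eq:model} as a mixture of such uniform measures and show that the weights have bounded expectation. This gives the upper bound in \eqref{eq:main}, Theorem~\ref{thm:upper}. The lower bound is Theorem~\ref{thm:lower} in Section~\ref{sec:lower}. Section~\ref{sec:example} treats the hammock potential and its spectral gap, and Section~\ref{sec:conclusion} lists what remains open.

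\section{Analysis of a special case}\label{sec:special}

Fix \emph{widths} $a_e\in(0,\infty)$ for $e\in E_\Lambda$, and put $a_e=1$ for all other edges. Let
\[
K_a=\{\phi\in\R^\Lambda:|\nabla_e\phi|\le a_e\text{ for all }e\},\qquad s_e(\phi)=a_e-|\nabla_e\phi| .
\]
We call $s_e$ the \emph{slack} of $e$. The symbols $\PP_a$, $\E_a$ and $\Var_a$ refer to the uniform measure on the bounded symmetric polytope $K_a$.

A vector field $u\in H^1(K_a;\R^\Lambda)$ is called \emph{tangent} if its normal component has zero trace on the boundary. Equivalently, $\nabla_eu$ has zero trace on every facet contained in $\{s_e=0\}$. As always, $u_x=0$ for $x\notin\Lambda$. For a set $B$ of sites, in particular for an edge, put
\[
J(B)=\sum_{x\in B}\sum_{z\in\Lambda}(\partial_zu_x)^2 .
\]
The first lemma is standard. It is the step that uses reversibility.

\begin{lemma}[The variance in terms of a tangent field]\label{lem:neumann}
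For every Lipschitz function $F$ on $K_a$ there is a tangent field $u$ such that
\[
\Var_aF=\E_a\ip{\partial F}u,\qquad \E_aJ(\Lambda)\le\Var_aF .
\]
\end{lemma}

\begin{proof}
Extend $F$ to a Lipschitz function on $\R^\Lambda$, and let $K^j$ be smooth bounded convex domains decreasing to $K_a$. Let $h_j\in H^2(K^j)$ be the mean zero solution of $-\sum_x\partial_x^2h_j=F-c_j$ with Neumann boundary condition, where $c_j$ is the mean of $F$ on $K^j$. On a smooth convex domain a Neumann solution satisfies
\[
\int_{K^j}\sum_{x,z}(\partial_x\partial_zh_j)^2\le\int_{K^j}\Big(\sum_x\partial_x^2h_j\Big)^2 ,
\]
see \cite[Theorem 3.1.1.1]{Gri}. Together with the Poincar\'e inequality this bounds the norms of $h_j$ in $H^2(K^j)$ uniformly in $j$.

Let $h$ be a weak limit point in $H^2(K_a)$, and put $u=\partial h$. Lower semicontinuity gives $\E_aJ(\Lambda)\le\Var_aF$. Since $\vol(K^j\setminus K_a)\to0$, the weak formulation passes to the limit:
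\[
\E_a\ip{\partial\zeta}u=\E_a[\zeta\,(F-\E_aF)]\qquad\text{for all Lipschitz }\zeta .
\]
By Green's formula $u$ is tangent. The choice $\zeta=F$ gives the identity.
\end{proof}

\subsection{Mean-square contraction}

Fix a tangent field $u$, and let $B$ be a box that meets $\Lambda$. A \emph{$B$-section} $\Sigma$ is the set of points of $K_a$ with prescribed values outside $B$. It is a polytope in $\R^{B\cap\Lambda}$, and the conditional law $\PP_\Sigma$ on it is uniform. By Fubini's theorem, almost every section has non-empty interior, carries $u$ as an $H^1$ function, and inherits the trace condition for all edges that meet $B\cap\Lambda$. We consider only such sections.

The Poincar\'e constant of a convex body of diameter $\ell$ is at most $\ell^2/\pi^2$ \cite{PW,Beb}. Hence, if $\Sigma$ has diameter at most $\ell$,
\begin{equation}\label{eq:PW}
\Var_\Sigma(\nabla_eu)\le\ell^2\,\E_\Sigma J(e).
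\end{equation}

Given $0\ne w\in\R^{B\cap\Lambda}$ and $\phi\in\Sigma$, consider the last point of the ray $\{\phi+tw:t\ge0\}$ that lies in $\Sigma$. We say that the ray \emph{exits through} $e$ if $\nabla_ew\neq0$ and $s_e=0$ at this point. Every ray exits through at least one edge. Let $Q_e(w)$ be the set of $\phi\in\Sigma$ whose ray exits through $e$.

\begin{lemma}[Exchange across an edge]\label{lem:exit}
Let $\Sigma$ have diameter at most $\ell$, and let $\bar u=\E_\Sigma u$. Then
\[
(\nabla_e\bar u)^2\,\PP_\Sigma(Q_e(w))\le6\,\ell^2\,\E_\Sigma J(e).
\]
\end{lemma}

\begin{proof}
Put $g=\nabla_eu$. The set $Q_e(w)$ is a union of chords of $\Sigma$ parallel to $w$. Almost every such chord ends in a facet contained in $\{s_e=0\}$. On almost every such chord $g$ is therefore absolutely continuous and vanishes at the exit point. The chords have length at most $\ell$, so
\[
\E_\Sigma[g^2\one_{Q_e(w)}]\le\ell^2\,\E_\Sigma|\partial g|^2\le2\,\ell^2\,\E_\Sigma J(e).
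\]
Now integrate $(\E_\Sigma g)^2\le2(g-\E_\Sigma g)^2+2g^2$ over $Q_e(w)$ and use \eqref{eq:PW}.
\end{proof}

A prescribed edge need not be an exit at all. We will therefore look for an exit in a whole cut. For $A\subset B$ let $\Gamma_B(A)$ be the set of edges that join $A$ to $B\setminus A$.

\begin{lemma}[Cuts along level sets]\label{lem:cut}
Let $v\in\R^\Lambda$, and let $e$ be an edge contained in a box $B$ with $\nabla_ev\ne0$. Then there is $A\subset B\cap\Lambda$ such that $e\in\Gamma_B(A)$ and
\[
|\nabla_{e'}v|\ge|\nabla_ev|/|B|\qquad\text{for all }e'\in\Gamma_B(A).
\]
\end{lemma}

\begin{proof}
The values of $v$ on $B$ divide the interval between its values at the two ends of $e$ into fewer than $|B|$ pieces. Split $B$ into the sites with values below and above the longest piece. All sites of $B\setminus\Lambda$ have the value zero, so they lie in the same part. Let $A$ be a part that contains none of them.
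\end{proof}

Call an edge \emph{$M$-exceptional} if $a_e>M$ or $s_e<1/M$. Fix numbers $M_0,M_1\ge1$ and an even integer $L\ge2$; they will be chosen in Section~\ref{sec:general}. In the rest of this section constants depend only on $d,M_0,M_1,L$. We say that $e$ is \emph{good} at $\phi$ if
\begin{enumerate}
\item[(a)] $a_e\le M_0$;
\item[(b)] the slacks along every self-avoiding path of $L$ edges that starts at an endpoint of $e$ add up to at least $6M_0$;
\item[(c)] no edge with an endpoint in $B(x_e,L)$ is $M_1$-exceptional.
\end{enumerate}

\begin{lemma}[Contraction on a good edge]\label{lem:good}
For $e\in E_\Lambda$ and almost every $B(x_e,L)$-section $\Sigma$,
\[
\E_\Sigma\big[(\nabla_eu)^2\,\one\{e\text{ is good}\}\big]\le C\,\E_\Sigma J(B(x_e,L+1)).
\]
\end{lemma}

\begin{proof}
Write $B=B(x_e,L)$, $B^+=B(x_e,L+1)$ and $\bar u=\E_\Sigma u$. We may assume that $e$ is good at some point $\phi^\circ\in\Sigma$. By (c) the diameter and the volume of $\Sigma$ are bounded by a constant. In view of \eqref{eq:PW} it suffices to show that $(\nabla_e\bar u)^2\le C\,\E_\Sigma J(B^+)$. Assume $\nabla_e\bar u\ne0$, and let $A$ be given by Lemma~\ref{lem:cut} for $\bar u$ and $B^+$. Put $\Gamma=\Gamma_{B^+}(A)$, and let $x$ be the endpoint of $e$ in $A$.

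Let $\tau(z)$ be the infimum, over paths from $x$ to $z$, of the total slack at $\phi^\circ$. Define
\[
w_z=\one_A(z)\,\max\{3M_0-\tau(z)/2,\,0\}.
\]
By (b), a site with $w_z\ne0$ is joined to $x$ by a path of fewer than $L$ edges. Hence $w\in\R^{B\cap\Lambda}$. Moreover,
\[
|\nabla_ew|=3M_0,\qquad |\nabla_{e'}w|\le s_{e'}(\phi^\circ)/2\quad\text{for }e'\notin\Gamma .
\]

Let $\phi$ agree with $\phi^\circ$ off $B\cap\Lambda$, with $|\phi-\phi^\circ|_\infty<1/(4M_1)$. By (c), $s_{e'}(\phi)>s_{e'}(\phi^\circ)/2$ for every edge $e'$ that meets $B$. So $\phi\in\Sigma$, and those of these edges that are not in $\Gamma$ keep a positive slack along the segment from $\phi$ to $\phi+w$. On the other hand, $|\nabla_e(\phi+w)|\ge3M_0-a_e>a_e$ by (a). The ray from $\phi$ thus exits through an edge of $\Gamma$.

These points $\phi$ form a cube whose probability in $\Sigma$ is bounded below. Since $|\Gamma|\le C$, some $e'\in\Gamma$ has $\PP_\Sigma(Q_{e'}(w))\ge c$. Lemmas~\ref{lem:cut} and~\ref{lem:exit} give
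\[
(\nabla_e\bar u)^2\le|B^+|^2\,(\nabla_{e'}\bar u)^2\le C\,\E_\Sigma J(B^+).\qedhere
\]
\end{proof}

An arbitrary edge is treated on a larger scale $r\ge1$, where we can afford only a polynomial loss in $r$. An \emph{$r$-crossing} from $e$ is a chain that starts with $e$ and ends when it first reaches distance $r$ from $e$. Let
\[
\mathcal G_{e,r}=\{\phi:\text{every $r$-crossing from $e$ contains a good edge}\}.
\]
Let $\rho_{e,r}$ be the least number $\rho\ge1$ such that every site of $B(x_e,r+L)$ is joined to the complement of this box by a path of total width at most $\rho$.

\begin{lemma}[Contraction on an arbitrary edge]\label{lem:arbitrary}
Let $e\in E_\Lambda$ and $r\ge1$. For almost every $B(x_e,r+L)$-section $\Sigma$ with $\PP_\Sigma(\mathcal G_{e,r})\ge1/2$,
\[
\E_\Sigma(\nabla_eu)^2\le C\,r^{4d}\,\rho_{e,r}^2\;\E_\Sigma J(B(x_e,r+L+1)).
\]
\end{lemma}

\begin{proof}
Write $B=B(x_e,r+L)$, $B^+=B(x_e,r+L+1)$ and $\bar u=\E_\Sigma u$. On $\Sigma$ each coordinate ranges over an interval of length at most $2\rho_{e,r}$. So the diameter of $\Sigma$ is at most $\ell=2\rho_{e,r}|B|^{1/2}$.

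If $\nabla_e\bar u=0$ the claim follows from \eqref{eq:PW}. Otherwise let $A$ be given by Lemma~\ref{lem:cut} for $\bar u$ and $B^+$. Let $\Gamma$ be the set of edges that can be reached from $e$ by a chain inside $\Gamma_{B^+}(A)$. It depends on $\Sigma$, but not on the point of $\Sigma$. We claim that some $e'\in\Gamma$ satisfies
\begin{equation}\label{eq:claim}
(\nabla_{e'}\bar u)^2\le C\,|B|\,\ell^2\,\E_\Sigma J(B^+).
\end{equation}
The lemma follows from \eqref{eq:claim}, \eqref{eq:PW} and $|\nabla_e\bar u|\le|B^+|\,|\nabla_{e'}\bar u|$.

Suppose first that $\Gamma$ contains an $r$-crossing from $e$. This crossing has at most $d|B|$ edges, and with probability at least $1/2$ one of them is good. So it contains an edge $e'$ with $\PP_\Sigma(e'\text{ is good})\ge1/(2d|B|)$. Then
\[
\frac{(\nabla_{e'}\bar u)^2}{2d|B|}\le2\Var_\Sigma(\nabla_{e'}u)+2\,\E_\Sigma\big[(\nabla_{e'}u)^2\,\one\{e'\text{ is good}\}\big].
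\]
The first term is bounded by \eqref{eq:PW}. Since $B(x_{e'},L)\subset B$, we may average Lemma~\ref{lem:good} over $\Sigma$ to bound the second. This proves \eqref{eq:claim}.

In the remaining case all edges of $\Gamma$ are at distance less than $r$ from $e$. A plaquette that contains an edge of $\Gamma$ then lies in $B(x_e,r)$. It has an even number of edges in $\Gamma_{B^+}(A)$, and all of them belong to $\Gamma$. Plaquettes generate the cycles of $\Z^d$ modulo two, so every cycle has an even number of edges in $\Gamma$. Hence $\Gamma$ is the full edge boundary of a set $A'\subset\Z^d$.

The complement of $B(x_e,r)$ is connected, because $d\ge2$, and it contains no edge of $\Gamma$. After replacing $A'$ by its complement if necessary, we have $A'\subset B(x_e,r)$. The complement of $\Lambda$ is infinite, connected and contains no edge of $\Gamma$, so also $A'\subset\Lambda$.

We may therefore take $w=\one_{A'}$. Every ray in this direction exits through an edge of $\Gamma$, so some $e'\in\Gamma$ has $\PP_\Sigma(Q_{e'}(w))\ge1/(d|B|)$. Lemma~\ref{lem:exit} gives \eqref{eq:claim}.
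\end{proof}

Let $R_e(\phi)$ be the least $r\ge1$ such that the $B(x_e,r+L)$-section $\Sigma$ through $\phi$ satisfies $\PP_\Sigma(\mathcal G_{e,r})\ge1/2$. Define the weights
\begin{equation}\label{eq:weights}
\omega_e=R_e^{5d+2}\,\rho_{e,R_e}^2 ,
\end{equation}
with $R_e=\omega_e=\infty$ if there is no such $r$. The weights depend on $a$ and $\phi$, but not on $u$.

\begin{proposition}[Mean-square contraction]\label{prop:contraction}
Every tangent field $u$ satisfies
\[
\E_a\sum_{e\in E_\Lambda}\frac{(\nabla_eu)^2}{\omega_e}\le C\,\E_aJ(\Lambda).
\]
\end{proposition}

\begin{proof}
The event $\{R_e=r\}$ is contained in the union of the sections to which Lemma~\ref{lem:arbitrary} applies, and $\rho_{e,r}$ does not depend on $\phi$. Hence
\[
\E_a\frac{(\nabla_eu)^2}{\omega_e}\le C\sum_{r\ge1}r^{-d-2}\,\E_aJ(B(x_e,r+L+1)).
\]
Now sum over $e$. For fixed $r$, each site is counted at most $Cr^d$ times.
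\end{proof}

\subsection{The $L^2$ estimate}

By duality, the contraction bounds the variance by a weighted $H^{-1}$ norm.

\begin{theorem}[Variance bound for fixed widths]\label{thm:weighted}
Suppose that the weights are finite $\PP_a$-almost surely. Let $F$ be Lipschitz on $K_a$, and let $\theta_e$, $e\in E_\Lambda$, be measurable functions on $K_a$ such that $\ip{\partial F}v=\sum_e\theta_e\nabla_ev$ for all $v\in\R^\Lambda$. Then
\[
\Var_aF\le C\,\E_a\sum_{e\in E_\Lambda}\omega_e\,\theta_e^2 .
\]
\end{theorem}

\begin{proof}
Take $u$ from Lemma~\ref{lem:neumann}. By the Cauchy--Schwarz inequality and Proposition~\ref{prop:contraction},
\[
\Var_aF=\E_a\sum_e\theta_e\nabla_eu\le\Big(\E_a\sum_e\omega_e\theta_e^2\Big)^{1/2}\big(C\Var_aF\big)^{1/2}.\qedhere
\]
\end{proof}

\begin{remark}
On a segment, $\theta$ would be the sequence of partial sums of $-\partial F$, up to an additive constant. The right-hand side is thus a weighted, higher-dimensional form of the metric used in \cite{GKS}.
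\end{remark}

\section{Upper bound for the general case}\label{sec:general}

Let $U$ satisfy \eqref{eq:U}. After adding a constant we may assume $U(0+)=0$. There is then a probability measure $m$ on $(0,\infty)$ such that
\[
e^{-U(t)}=m([|t|,\infty))\quad\text{for almost every }t,\qquad \int t\,m(dt)=\frac12\int_\R e^{-U}<\infty .
\]
Therefore \eqref{eq:model} is the $\phi$-marginal of
\[
\PP(da,d\phi)=\frac1Z\,\one\{\phi\in K_a\}\,d\phi\prod_{e\in E_\Lambda}m(da_e),
\]
and the conditional law of $\phi$ given $a$ is $\PP_a$. A decomposition of this kind is used in \cite{CP}. We first compare the widths with independent variables, as is done for Gaussian mixtures in \cite{Sel}. From now on constants depend only on $d$ and $U$.

\begin{lemma}[Law of one width]\label{lem:width}
Let $e\in E_\Lambda$. For all $a$ and all $t>0$ we have $\PP_a(s_e<t)\le t/a_e$. Moreover, there is a function $\delta$, depending only on $m$, with $\delta(b)\to0$ as $b\to0$ and
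\[
\PP\big(a_e\notin[b,1/b]\ \big|\ a_{e'},\,e'\ne e\big)\le\delta(b)\qquad(0<b<1).
\]
\end{lemma}

\begin{proof}
Fix the other widths, and let $z(t)$ be the volume of $K_a$ when $a_e=t$. The conditional law of $a_e$ is proportional to $z(t)\,m(dt)$. We have $z(t)=\int_{-t}^tp$, where $p$ is the density of $\nabla_e\phi$ under Lebesgue measure on the bounded polytope defined by the other constraints. The function $p$ is even and log-concave, so it is non-increasing on $[0,\infty)$. Thus $z$ is non-decreasing and $z(t)/t$ is non-increasing.

For $t<a_e$ it follows that $\PP_a(s_e\ge t)=z(a_e-t)/z(a_e)\ge1-t/a_e$. It also follows that the conditional law of $a_e$ is stochastically larger than $m$, and stochastically smaller than the normalization of $t\,m(dt)$. This gives the second claim.
\end{proof}

The measure $t\,m(dt)$ may have no moments. The next lemma compensates for this.

\begin{lemma}[Three large widths]\label{lem:three}
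For any three distinct edges $e_1,e_2,e_3$ and all $t>0$,
\[
\PP\big(\min_ia_{e_i}>t\big)\le C\,t^{-3}.
\]
\end{lemma}

\begin{proof}
Fix $M>1$ with $\delta(1/M)\le1/2$. We may assume that $t\ge9M$, that all $e_i\in E_\Lambda$ and that $m((9M,\infty))>0$, since the bound is trivial otherwise.

Within a coordinate plane, the endpoints of $e_i$ are joined by three edge-disjoint paths that avoid $e_i$, of lengths $3$, $3$ and $9$. One of them also avoids the other two edges $e_j$. Let $T$ be the union of the three paths so chosen, and let $W$ be the event that $a_e\le M$ for all $e\in T$. By Lemma~\ref{lem:width}, the conditional probability of $W$ given the widths outside $T$ is at least $2^{-27}$. Hence
\[
\PP\big(\min_ia_{e_i}>t\big)\le2^{27}\,\PP\big(W,\ \min_ia_{e_i}>t\big).
\]
On $W$ the constraint of $e_i$ is redundant once $a_{e_i}\ge9M$, so the function $z$ for this edge is constant on $[9M,\infty)$. On $W$, the conditional probability of $a_{e_i}>t$ given all other widths is therefore at most $m((t,\infty))/m((9M,\infty))\le C/t$. Apply this for $i=1,2,3$ in turn.
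\end{proof}

Next we show that exceptional edges are sparse. For Lipschitz surfaces, estimates of this type were proved in \cite{MiP,CP}. Our proof uses the comparison between the entropy and the maximum of a log-concave density \cite{BM}.

\begin{lemma}[Exceptional edges]\label{lem:sparse}
For every $\varepsilon>0$ there is $M=M(\varepsilon,d,U)\ge1$ such that, for every finite set $T$ of edges,
\[
\PP(\text{all edges of $T$ are $M$-exceptional})\le\varepsilon^{|T|}.
\]
\end{lemma}

\begin{proof}
Edges outside $E_\Lambda$ are never exceptional, so assume $T\subset E_\Lambda$. Choose $T'\subset T$ with $|T'|\ge|T|/(d\,7^d)$ whose edges are at mutual distance at least $4$. For $e\in T'$ fix an endpoint $y_e\in\Lambda$. No edge of $\Z^d$ contains two of these sites.

Let $0<b<1$ and $M\ge1/b$. Call $e\in T'$ \emph{regular} if all edges at $y_e$ have widths in $[b,1/b]$. By Lemma~\ref{lem:width}, any $j$ given edges of $T'$ are all irregular with probability at most $(2d\,\delta(b))^j$.

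Condition on $a$, and let $e_1,\dots,e_k$ be the regular edges. The vector $\eta=(\nabla_{e_i}\phi)_{i\le k}$ has an even log-concave density $p$, which is maximal at $0$. Let $H=-\int p\log p$. For $0<t<1$, integrate $p(t\eta)\ge p(\eta)^tp(0)^{1-t}$ and use Jensen's inequality. This gives $t^{-k}\ge\exp\big((1-t)(H+\log p(0))\big)$. Letting $t\to1$ we obtain $\log p(0)\le k-H$.

The heights off $y=y_{e_i}$ determine $\eta_j$ for all $j\ne i$. Given these heights, $\eta_i$ is uniform on an interval of length at least $\min_{e\ni y}s_e$. Since conditioning reduces entropy, the chain rule gives
\[
H\ge-\sum_{i=1}^k\sum_{e\ni y_{e_i}}\E_a\log_+\frac1{s_e}\ge-\frac{2dk}b .
\]
The last step uses $\PP_a(s_e<e^{-t})\le e^{-t}/b$ from Lemma~\ref{lem:width}. Thus $p\le e^{k(1+2d/b)}$.

A regular edge is $M$-exceptional only if its slack is less than $1/M$. Requiring this of all $e_i$ confines $\eta$ to a set of volume at most $(2/M)^k$. Summing over the possible sets of regular edges, we bound the probability in the statement by
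\[
\Big(2d\,\delta(b)+\frac2M\,e^{1+2d/b}\Big)^{|T'|}.
\]
Choose first $b$ small and then $M$ large.
\end{proof}

We can now fix the parameters in the definition of a good edge.

\begin{lemma}[Crossings contain good edges]\label{lem:peierls}
There are $M_0,M_1,L$, depending only on $d$ and $U$, such that $\PP(\mathcal G_{e,r}^c)\le Ce^{-cr}$ for all $e$ and $r$.
\end{lemma}

\begin{proof}
For $z\in\Z^d$ let $E_z$ be the set of edges with base point in $B(Lz,3L)$. Call $z$ \emph{bad} if one of the following holds:
\begin{enumerate}
\item[(i)] some chain of $L$ edges in $E_z$ has at least $L/2$ edges that are $M_0$-exceptional;
\item[(ii)] some edge of $E_z$ is $M_1$-exceptional.
\end{enumerate}
Let $q\in(0,1)$ be a small number depending only on $d$. Take $M_0$ from Lemma~\ref{lem:sparse} with $\varepsilon_0=(4d\,3^d)^{-2}$. Then take an even $L\ge12M_0^2$ with $d(6L+1)^d\,2^{-L}\le q$. Finally take $M_1$ from Lemma~\ref{lem:sparse} with $\varepsilon_1=q/(d(6L+1)^d)$.

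There are at most $|E_z|(2d\,3^d)^L$ choices for a set of $L/2$ edges witnessing (i), and this number times $\varepsilon_0^{L/2}$ is at most $q$. Likewise $|E_z|\,\varepsilon_1\le q$. Consider $k$ sites at mutual distance at least $7$, so that their sets $E_z$ are disjoint. If all of them are bad, at least half are bad for the same reason. By Lemma~\ref{lem:sparse} this has probability at most $2^{k+1}q^{k/2}$.

Suppose that $z$ is not bad, and that a chain of $L$ edges starts with a base point in $Lz+\{0,\dots,L-1\}^d$. By the failure of (i), the chain contains an edge $e'$ that is not $M_0$-exceptional. All edges that appear in conditions (b) and (c) for $e'$ lie in $E_z$. Condition (b) holds because each of the paths has total slack at least $L/(2M_0)\ge6M_0$. Condition (c) holds by the failure of (ii). So $e'$ is good.

Now let $r\ge3L$, and suppose that some $r$-crossing from $e$ contains no good edge. Follow it until it first reaches distance $r-L$. Each edge $e'$ met so far is followed by at least $L$ further edges, so the site $\lfloor x_{e'}/L\rfloor$ is bad. These sites contain a self-avoiding path of $n=\lfloor r/L\rfloor-2$ sites, with steps of $\ell^\infty$ length one and a prescribed starting point. There are at most $3^{dn}$ such paths, and each contains $k=\lceil n/13^d\rceil$ sites at mutual distance at least $7$. Hence
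\[
\PP(\mathcal G_{e,r}^c)\le3^{dn}\,2^{k+1}q^{k/2}\le2e^{-n},
\]
provided that $q$ is small enough.
\end{proof}

\begin{theorem}[Upper bound for the covariance]\label{thm:upper}
Let $d\ge2$ and let $U$ satisfy \eqref{eq:U}. There is $C=C(d,U)<\infty$ such that, for every finite $\Lambda\subset\Z^d$ with connected complement and every $f\in\R^\Lambda$,
\[
\E\ip f\phi^2\le C\,\ip f{G_\Lambda f}.
\]
\end{theorem}

\begin{proof}
We first show that $\E\,\omega_e\le C$. If $R_e>r$, then $\mathcal G_{e,r}^c$ has conditional probability more than $1/2$ given $a$ and the section at scale $r$. By Markov's inequality and Lemma~\ref{lem:peierls},
\begin{equation}\label{eq:Rtail}
\PP(R_e>r)\le2\,\PP(\mathcal G_{e,r}^c)\le Ce^{-cr}.
\end{equation}

Let $n=2(r+L)+1$ and $t\ge1$. Every site of $B(x_e,r+L)$ is joined to the complement of this box by three edge-disjoint straight paths of at most $n$ edges. If $\rho_{e,r}>t$, then for some site each of these paths contains an edge of width more than $t/n$. Lemma~\ref{lem:three} gives
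\[
\PP(\rho_{e,r}>t)\le n^d\,n^3\,C\,(n/t)^3 ,
\]
and hence $\E\rho_{e,r}^{5/2}\le Cr^{d+6}$. By \eqref{eq:weights}, \eqref{eq:Rtail} and H\"older's inequality,
\[
\E\,\omega_e\le\sum_{r\ge1}r^{5d+2}\,\big(\E\rho_{e,r}^{5/2}\big)^{4/5}\,\PP(R_e\ge r)^{1/5}\le C .
\]

Now apply Theorem~\ref{thm:weighted} to $F=\ip f\phi$ with $\theta_e=\nabla_eG_\Lambda f$, which is not random. The polytope $K_a$ is symmetric, so $\E_aF=0$ for every $a$. Therefore
\[
\E F^2=\E[\Var_aF]\le C\sum_e\theta_e^2\,\E\,\omega_e\le C\,\ip f{G_\Lambda f}.\qedhere
\]
\end{proof}

\section{Lower bound for the general case}\label{sec:lower}

The lower bound is an argument of Mermin--Wagner type. A deterministic shift of the surface would violate the constraints, so sites joined by edges of small slack must be moved together. This idea is due to Richthammer \cite{Ric} and was adapted to surfaces in \cite{MiP}. We use an infinitesimal version of it.

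\begin{theorem}[Lower bound for the covariance]\label{thm:lower}
In the setting of Theorem~\ref{thm:upper} there is $c=c(d,U)>0$ such that
\[
\E\ip f\phi^2\ge c\,\ip f{G_\Lambda f}.
\]
\end{theorem}

\begin{proof}
Let $f\ne0$, and put $\psi=G_\Lambda f$ and $\mathcal E=\ip f\psi=\sum_e(\nabla_e\psi)^2$. Let $T$ be the set of $M$-exceptional edges, and let $\mathcal C(x)$ be the set of sites connected to $x$ by edges of $T$. There are at most $C_d^n$ connected sets of $n$ edges that contain a given edge. By Lemma~\ref{lem:sparse} we can thus fix $M$ such that
\begin{equation}\label{eq:cluster}
\E\big[|\mathcal C(x_e)|^3\,\one\{e\in T\}\big]\le\frac1{16d}\qquad\text{for all }e.
\end{equation}

Choose a smooth $\chi\colon\R\to[0,1]$ with $\chi=0$ on $(-\infty,1/(2M)]$, $\chi=1$ on $[1/M,\infty)$ and $|\chi'|\le4M$. For $e\in E_\Lambda$ set
\[
p_e=1-\chi(a_e-\nabla_e\phi)\,\chi(a_e+\nabla_e\phi).
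\]
For $O\subset E_\Lambda$ define $\psi^O\in\R^\Lambda$ as follows. On a component of the graph $(\Z^d,O)$ that is contained in $\Lambda$, it equals the mean of $\psi$ over that component. On all other components it is zero. Put
\[
u=\sum_{O\subset E_\Lambda}\psi^O\prod_{e\in O}p_e\prod_{e\in E_\Lambda\setminus O}(1-p_e).
\]
This field is smooth in $\phi$. Where $s_e\le1/(2M)$ we have $p_e=1$ and hence $\nabla_eu=0$. It follows that both $u$ and $v=u\Div u-\sum_zu_z\partial_zu$ are tangent. Since $\Div v=(\Div u)^2-\sum_{x,z}\partial_xu_z\,\partial_zu_x$, the divergence theorem gives
\begin{equation}\label{eq:ibp}
\E_a\ip fu=-\E_a\big[\ip f\phi\Div u\big],\qquad \E_a(\Div u)^2\le\E_aJ(\Lambda).
\end{equation}

For $e\notin T$, both $p_e$ and its derivative vanish. For $O\subset T$, the value $\psi^O_x$ lies between the minimum and the maximum of $\psi$ on $\mathcal C(x)$. Denote the difference of these two numbers by $o(x)$. Then
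\[
|u_x-\psi_x|\le o(x),\qquad|\partial_zu_x|\le16dM\,o(x)\,\one\{z\in\mathcal C(x)\}.
\]
Furthermore, $o(x)^2\le|\mathcal C(x)|\sum_{e\in T,\,e\subset\mathcal C(x)}(\nabla_e\psi)^2$. Summing over $x$ and $z$ and using \eqref{eq:cluster}, we find
\[
\E|u-\psi|^2\le\frac{\mathcal E}{16d},\qquad\E J(\Lambda)\le16dM^2\,\mathcal E .
\]
The discrete Laplacian has norm at most $4d$, so $|f|^2\le4d\,\mathcal E$. Consequently $\E\ip fu\ge\mathcal E/2$. By \eqref{eq:ibp} and the Cauchy--Schwarz inequality,
\[
\mathcal E^2/4\le16dM^2\,\mathcal E\;\E\ip f\phi^2 .\qedhere
\]
\end{proof}

Since $\phi$ and $-\phi$ have the same law, Theorems~\ref{thm:upper} and~\ref{thm:lower} together prove \eqref{eq:main}.

\section{Example: the hammock potential}\label{sec:example}

For the hammock potential all widths equal one, and $\phi$ is uniform on the polytope $K$ of functions that vanish off $\Lambda$ and change by at most one along each edge. The spectral gap of reflected Brownian motion in $K$, generated by the Neumann Laplacian, is
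\[
\gamma=\inf\big\{\E|\partial F|^2/\Var F:\ F\in H^1(K),\ \Var F\neq0\big\}.
\]
To estimate it we use a theorem of E.~Milman \cite{Mil}: for the uniform measure on a convex body, $1/\gamma$ is at most a universal constant times the supremum of $\Var F$ over all $1$-Lipschitz functions $F$.

\begin{corollary}[Uniform Lipschitz functions]
Let $U$ be the hammock potential and $\Lambda=B(0,N)$ with $N\ge2$. The following hold with constants that depend only on $d$.
\begin{enumerate}
\item If $d\ge3$, then $\Var\phi_x\le C$ for all $x\in\Lambda$.
\item If $d=2$, then $c\log N\le\Var\phi_0\le C\log N$.
\item For all $d\ge2$, we have $c\,N^{-2}\le\gamma\le C\,N^{-2}$.
\end{enumerate}
\end{corollary}

\begin{proof}
The first two statements follow from \eqref{eq:main} and the classical estimates for $G_\Lambda(x,x)$. The largest eigenvalue of $G_\Lambda$ is of order $N^2$. Taking $F=\ip f\phi$ with a corresponding eigenvector $f$, Theorem~\ref{thm:lower} gives $\gamma\le CN^{-2}$.

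For the converse, note that $\rho_{e,r}\le r+L+1$. By \eqref{eq:Rtail} the weights therefore have bounded moments of every order. Let $p=2d/(d+2)$. The Sobolev inequality on $\Z^d$ and H\"older's inequality give, for $v\in\R^\Lambda$,
\[
|v|^2\le C\Big(\sum_{e\in E_\Lambda}|\nabla_ev|^p\Big)^{2/p}\le C\,\Omega\sum_{e\in E_\Lambda}\frac{(\nabla_ev)^2}{\omega_e},\qquad\Omega=\Big(\sum_{e\in E_\Lambda}\omega_e^{d/2}\Big)^{2/d}.
\]
By Jensen's inequality $\E\,\Omega\le CN^2$. Let $F$ be $1$-Lipschitz and take $u$ from Lemma~\ref{lem:neumann}. Proposition~\ref{prop:contraction} yields
\[
\Var F\le\E|u|\le C\,(\E\,\Omega)^{1/2}\,(\Var F)^{1/2}.
\]
Thus $\Var F\le CN^2$, and Milman's theorem gives $\gamma\ge cN^{-2}$.
\end{proof}

\section{Conclusion}\label{sec:conclusion}

For even monotone potentials, the question of Brascamp, Lieb and Lebowitz has a positive answer in every dimension $d\ge2$: each linear observable has the same variance as in the Gaussian free field, up to constants. The exchanges at contacts contract in mean square at the rate of a discrete Laplacian. This takes over the role that $U''$ plays in the Brascamp--Lieb inequality.

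Monotonicity of $U$ and the zero boundary values make the polytopes $K_a$ symmetric, and we use this symmetry throughout Section~\ref{sec:general}. Tilted surfaces and multi-well potentials are therefore not covered. The absence of holes is needed only in the second case of Lemma~\ref{lem:arbitrary}. We also do not identify a scaling limit, for which the two-sided bound \eqref{eq:main} is a natural first step.

\end{document}
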